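\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{claim}{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LB}{\operatorname{LB}}
\newcommand{\dist}{\operatorname{dist}}

\title{Generic triangulations and the $2r+1$ conjecture for bivariate splines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A bivariate spline of smoothness $r$ and degree $d$ is a $C^r$ function on a triangulated polygon which is a polynomial of degree at most $d$ on each triangle. Schumaker gave a lower bound for the dimension of the space of such functions, and in 1990 Alfeld and Schumaker proved that generic triangulations attain it when $d\geq 3r+1$. The $2r+1$ conjecture of Schenck and Stiller asserts that the bound is attained whenever $d\geq 2r+1$. This is known to fail for special vertex positions, but the generic case remained open for every $r\geq 2$. We settle that case. That is, we prove that Schumaker's bound is the exact dimension for every generic triangulation, every $r$ and every $d\geq 2r+1$.
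\end{abstract}

\section{Introduction}

A \emph{triangulation} $\Delta$ is a finite simplicial complex in $\R^2$ whose union is a closed topological disc. For integers $d>r\geq 0$, the \emph{spline space} $C^r_d(\Delta)$ consists of the $C^r$ functions on this disc whose restriction to each triangle is a polynomial of degree at most $d$. The problem of finding its dimension arose in the finite element method and goes back to Strang \cite{Str}; see \cite{LS} for background. The answer can change when the vertices are moved slightly. It is therefore natural to consider \emph{generic} triangulations, those whose vertex coordinates are algebraically independent over $\mathbb{Q}$.

Let $E^\circ$ and $V^\circ$ be the sets of interior edges and interior vertices of $\Delta$, and let $s_v$ be the number of distinct slopes of edges at $v$. In the generic case $s_v$ is the degree of $v$. Put
\[
\LB(\Delta,r,d)=\binom{d+2}{2}+\binom{d-r+1}{2}|E^\circ|-\sum_{v\in V^\circ}\sum_{j=1}^{d-r}\min\{js_v,\,r+j+1\}.
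\]

\begin{lemma}[Schumaker \cite{Schu}]
Every triangulation satisfies $\dim C^r_d(\Delta)\geq \LB(\Delta,r,d)$.
\end{lemma}

When $r=1$, Billera \cite{Bil}, using a theorem of Whiteley \cite{Wmat}, proved that equality holds for generic triangulations in every degree. For general $r$ the following is known.

\begin{theorem}[Hong \cite{Hong}, Alfeld and Schumaker \cite{AS}]\label{thm:known}
We have $\dim C^r_d(\Delta)=\LB(\Delta,r,d)$ if $d\geq 3r+2$, or if $d=3r+1$ and $\Delta$ is generic.
\end{theorem}

The \emph{$2r+1$ conjecture} \cite{SSt} states that equality holds for all $d\geq 2r+1$. Yuan and Stillman \cite{YS} found a counterexample, and Schenck, Stillman and Yuan \cite{SSY} showed that equality can fail in degree about $2.2r$. These examples have vertices in special position. For generic triangulations and $r\geq 2$ we know of no improvement on the threshold in Theorem \ref{thm:known}, even for $C^2$ splines of degree 5 or 6. We prove the generic case of the conjecture.

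\begin{theorem}\label{thm:main}
Let $\Delta$ be a generic triangulation, let $r\geq 0$ and let $d\geq 2r+1$. Then $\dim C^r_d(\Delta)=\LB(\Delta,r,d)$.
\end{theorem}

For example, a generic triangulation with $n_3$ interior vertices of degree three has $\dim C^2_5(\Delta)=21+6|E^\circ|-15|V^\circ|+n_3$.

Our method comes from rigidity theory. If an edge $au$ of a triangulation $G$ lies in exactly two triangles, then \emph{contracting} it gives a triangulation $G/au$. The reverse operation is a \emph{vertex split}. Whiteley \cite{Wsplit,Wmat} analysed this operation for frameworks and for $C^1$ splines by letting $u$ tend to $a$. For higher smoothness, information is lost in this limit and one does not recover the spline problem on $G/au$.

We deal with this by borrowing an idea from Monks and Nixon's work \cite{MN} on the rigidity of 5-regular graphs. Their contractions also leave the class under study. They respond by proving a theorem for a larger class, in which one designated vertex is exempt from the hypothesis. Here every contraction is made into one designated vertex, the root, and only the conditions at the root are relaxed.

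We finish the introduction with an outline. In Section \ref{sec:dual} we recast the theorem as a statement about `motions' of an arrangement of lines. In Section \ref{sec:contract} we define the relaxed problem and show that a vertex of degree at least four can be split off the root with no further loss. Vertices of degree three are harder, and in Subsection \ref{subsec:three} we insert them only when their neighbours have large enough degree. If there is no separating triangle, the reductions can be ordered so that these results cover all but at most one vertex. To handle that vertex, one edge at the root retains a stronger condition throughout the induction. We complete the proof in Subsection \ref{subsec:proof} by gluing along separating triangles.

\section{Splines and arrangements of lines}\label{sec:dual}

For the rest of the paper we put
\[
m=r+1,\qquad t=\lceil m/2\rceil,\qquad T=m+1-t=\lfloor m/2\rfloor+1,
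\]
so that $m\leq 2t$ and $t\leq T$. Let $\F$ be the space of forms of degree $2m-1$ in $\R[X,Y,Z]$, with a fixed inner product. We use the same symbol for a linear form and the projective line it defines, and for a homogeneous ideal and its intersection with $\F$. The ideal of a point $P$ is $I_P$.

\subsection{Motions}

Place $\Delta$ in the plane $x_3=1$ of $\R^3$. Let $\ell_e\in R=\R[x_1,x_2,x_3]$ be a non-zero linear form vanishing on the edge $e$, and put $J_e=(\ell_e^{r+1})$ and $J_v=\sum_{e\ni v}J_e$. After orienting the edges, the signed incidence matrix defines a map
\[
\partial:\bigoplus_{e\in E^\circ}J_e\longrightarrow\bigoplus_{v\in V^\circ}J_v .
\]

\begin{lemma}[Schenck and Stillman \cite{SS}, see also \cite{Bil,GS}]\label{lem:coker}
We have $\dim C^r_d(\Delta)=\LB(\Delta,r,d)+\dim(\operatorname{coker}\partial)_d$.
\end{lemma}

We dualise using the correspondence between powers of linear forms and multiple points, which Geramita and Schenck \cite{GS} applied to splines. A \emph{placement} assigns a line $L_v$ to each vertex $v$ so that no three of the lines are concurrent. Write $P_{uv}=L_u\cap L_v$ and $I_{uv}=(L_u,L_v)$. A \emph{motion} assigns a form $\phi_v\in\F$ to each vertex so that $\phi_v=0$ on the boundary and $\phi_u-\phi_v\in I_{uv}^m$ for each edge $uv$. It is \emph{trivial} if $\phi_u,\phi_v\in I_{uv}^m$ for each edge $uv$.

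\begin{lemma}\label{lem:dual}
If a generic triangulation $\Delta$ has a placement with only trivial motions, then $\dim C^r_d(\Delta)=\LB(\Delta,r,d)$ for all $d\geq 2r+1$.
\end{lemma}

\begin{proof}
Form $\partial$ using the coefficients of $L_v$ as homogeneous coordinates for $v$. The coefficients of $\ell_{uv}$ are then the coordinates of $P_{uv}$. Let $R$ act on $\R[X,Y,Z]$ by differentiation, so that $\F$ is dual to $R_{2r+1}$. A form $\phi\in\F$ is orthogonal to $(J_{uv})_{2r+1}$ if and only if it is annihilated by $\ell_{uv}^{r+1}$, that is, if and only if $\phi\in I_{uv}^m$. Hence the dual of $(\operatorname{coker}\partial)_{2r+1}$ is the space of motions modulo trivial motions, and $\partial$ is onto in degree $2r+1$.

The dimension of the target is the same for all placements (see (\ref{eq:level}) below). Viewed as a map into $\bigoplus_v R_{2r+1}$, $\partial$ has a matrix whose entries are integer polynomials in the coordinates, so its rank is maximal at generic points. Thus $(\operatorname{coker}\partial)_{2r+1}=0$ for $\Delta$. The cokernel is generated in degree $r+1$, so it also vanishes in all higher degrees. Now apply Lemma \ref{lem:coker}.
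\end{proof}

\subsection{Multiple points on a line}

Extend a linear form $L$ to coordinates $(L,A,B)$ and write $\phi\in\F$ as $\sum_i L^i\phi_i(A,B)$. We call $\phi_i$ the \emph{$i$-th level} of $\phi$ along $L$. It is a binary form of degree $2m-1-i$. For $P\in L$, we have $\phi\in I_P^m$ if and only if $\phi_i$ vanishes to order at least $m-i$ at $P$ for all $i<m$.

For a non-zero binary form $q(A,B)$ of degree $n$, let $N(q)$ be the space of all $\phi\in\F$ such that $q^{m-i}$ divides $\phi_i$ for all $i<m$. Its $i$-th level has dimension
\begin{equation}\label{eq:level}
\max\{0,\ m-(n-1)(m-i)\}\qquad (i<m).
\end{equation}
If $q$ has distinct zeros $P_1,\dots,P_n$ on $L$, then $N(q)=\bigcap_j I_{P_j}^m$ and we denote it by $N(P_1,\dots,P_n)$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(a)]
\item If $\deg q\geq 3$ then $N(q)\subseteq(L^T)$.
\item If distinct lines $L,L'$ meet at $P$, then $(L^t)\cap(I_P^m+(L'^{\,t}))\subseteq I_P^m$.
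\item If $L$ meets $X,Y,Z$ at distinct points $P_X,P_Y,P$, then
\[
(I_{P_X}^m+(X^T))\cap(I_{P_Y}^m+(Y^T))\cap(I_P^m+(Z^t))\subseteq (X^TY^TZ^t)+N(P_X,P_Y,P).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from (\ref{eq:level}). Part (b) holds because the ideals are monomial in $L,L'$ and $2t\geq m$. For (c), since $2t\leq t+T=m+1$, a form $\phi$ in the left side lies in each of $(X^T,L^t)$, $(Y^T,L^t)$ and $(Z^t,L^t)$. Modulo each of these ideals the other two variables are non-zero-divisors. Hence $\phi=X^TY^TZ^t\chi+L^t\chi'$ for some $\chi,\chi'$. The last term lies in $N(P_X,P_Y,P)$ by (b).
\end{proof}

We will use two classical facts. The first follows from the Vandermonde determinant and the second from the Wronskian.

\begin{lemma}\label{lem:classical}
\begin{enumerate}[(a)]
\item A non-zero polynomial in $\R[\zeta]$ with at most $\ell$ terms is not divisible by $(\zeta-1)^\ell$.
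\item Let $W$ be a space of real binary forms of a fixed degree. For all but finitely many points $P$ and all $\ell\geq0$, the members of $W$ vanishing to order at least $\ell$ at $P$ form a space of dimension $\max\{0,\dim W-\ell\}$.
\end{enumerate}
\end{lemma}

\subsection{Limits}

Limits of subspaces are taken in a Grassmannian, so they preserve dimension.

\begin{lemma}\label{lem:stable}
Let $A_1(\eps),\dots,A_k(\eps)$ be subspaces of a Euclidean space which converge to $A_1,\dots,A_k$ as $\eps\to0$. Suppose that subspaces $N(\eps)\subseteq\bigcap_jA_j(\eps)$ converge to $\bigcap_jA_j$. Then there is a constant $C$ such that $\dist(\phi,N(\eps))\leq C\max_j\dist(\phi,A_j(\eps))$ for all $\phi$ and all small $\eps$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of unit vectors, orthogonal to $N(\eps)$, whose distances from the $A_j(\eps)$ tend to zero. A limit point lies in $\bigcap_jA_j$ and is orthogonal to it, a contradiction.
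\end{proof}

For $P\in L$, take another line $\mu$ through $P$ and define
\begin{align*}
Q(L,P)&=I_P^m+(L^i\mu^j:\ 3i+j\geq 2m),\\
Q^+(L,P)&=I_P^m+(L^i\mu^j:\ 3i+j\geq 2m-2,\ i\geq t).
\end{align*}
These ideals do not depend on $\mu$, and $Q(L,P)\subseteq Q^+(L,P)\subseteq I_P^m+(L^t)$.

\begin{lemma}\label{lem:limit}
\begin{enumerate}[(a)]
\item The space $I_P^m+N(q)$ depends continuously on the point $P\in L$ and the cubic $q$, provided $q(P)\neq0$.
\item Let $P_1,P_2,P$ be distinct points of $L$. If distinct points $P',P''$ of $L$ tend to $P$, then $I_{P'}^m+N(P_1,P_2,P'')$ tends to $Q(L,P)$, level by level.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i<m$ and put $\ell=m-i$ and $D=\max\{0,2i-m\}$. In an affine coordinate $\zeta$ on $L$, the $i$-th level of $N(q)$ is $q^\ell\,\R[\zeta]_{<D}$. When $q(P)\neq 0$, the $i$-th level of $I_P^m+N(q)$ therefore has codimension $\max\{0,\ell-D\}$. This is constant, which gives (a).

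It also gives (b) at this level unless $0<D<\ell$. In that case let $P'$ be $\zeta=0$ and $P''$ be $\zeta=\delta$, and work modulo $\zeta^\ell$. The factors of $q$ belonging to $P_1,P_2$ converge to units. So it suffices to show that $(\zeta-\delta)^\ell\,\R[\zeta]_{<D}$ tends to the space of multiples of $\zeta^{\ell-D}=\zeta^{2m-3i}$. By Lemma \ref{lem:classical}(a), no non-zero member of $(\zeta-1)^\ell\,\R[\zeta]_{<D}$ omits all of the terms $\zeta^{\ell-D},\dots,\zeta^{\ell-1}$. Hence, modulo $\zeta^\ell$, this space has a basis $\zeta^j+g_j$, for $\ell-D\leq j<\ell$, with $\deg g_j<\ell-D$. For general $\delta$ we obtain the basis $\zeta^j+\delta^jg_j(\zeta/\delta)$, which tends to $\zeta^j$.
\end{proof}

\section{Contractions in rooted triangulations}\label{sec:contract}

A \emph{plane triangulation} is a simple plane graph in which every face, including the outer face, is a triangle. A triangle is \emph{separating} if it does not bound a face. A \emph{rooted triangulation} is a plane triangulation with outer face $abc$ and \emph{root} $a$, in which at most one interior neighbour of $a$ is \emph{marked}.

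We fix a \emph{frame}, consisting of:
\begin{itemize}
\item three non-concurrent lines $L_a,L_b,L_c$;
\item a point $P^*\in L_a$ distinct from $P_{ab}$ and $P_{ac}$;
\item sets $M_b\subset L_b$ and $M_c\subset L_c$ of four points each, with $P_{ab},P_{bc}\in M_b$ and $P_{ac},P_{bc}\in M_c$.
\end{itemize}
The frame need not be generic. In a placement of a rooted triangulation we require that the outer vertices have the given lines, that the lines of interior vertices avoid $M_b\cup M_c$, and that such a line contains $P^*$ if and only if its vertex is marked.

A \emph{relaxed motion} assigns a form $\phi_v\in\F$ to each vertex $v\neq a$ so that:
\begin{enumerate}[(M1)]
\item $\phi_u-\phi_v\in I_{uv}^m$ for each edge $uv$ not incident with $a$;
\item $\phi_b\in N(M_b)$ and $\phi_c\in N(M_c)$;
\item $\phi_v\in I_{av}^m+(L_a^t)$ for each neighbour $v$ of $a$;
\item $\phi_v\in Q^+(L_a,P^*)$ if $v$ is marked.
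\end{enumerate}
The \emph{points of $v$} are the points $P_{uv}$ for all neighbours $u$ of $v$, together with $M_v$ if $v\in\{b,c\}$. Let $N_v$ be the intersection of the spaces $I_P^m$ over the points $P$ of $v$. A relaxed motion is \emph{trivial} if $\phi_v\in N_v$ for all $v\neq a$. A placement is \emph{good} if all of its relaxed motions are trivial, and a rooted triangulation is \emph{good} if it has a good placement.

\subsection{Reducibility}

A \emph{fan} is a sequence $z_1,\dots,z_f$ of consecutive interior neighbours of $a$, each of degree four, with a common neighbour $h\neq a$ that is not adjacent to $a$. To \emph{remove} the fan we delete $z_1,\dots,z_f$ and add the edge $ah$. The next lemma and its proof are essentially those of Biedl and Derka \cite{BD}.

\begin{lemma}\label{lem:reducible}
Let $G$ be a plane triangulation with outer face $abc$, at least two interior vertices and no separating triangle. Then one of the following holds.
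\begin{enumerate}[(i)]
\item For some interior neighbour $u$ of $a$, $G/au$ has no separating triangle.
\item Removing some fan leaves a plane triangulation with at least two interior vertices and no separating triangle.
\item Removing some fan with $f\geq2$ leaves $K_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The hypotheses imply that $G$ has minimum degree at least four and that each edge is in exactly two triangles. Let $b=v_0,\dots,v_k=c$ be the neighbours of $a$ in order. Then $k\geq3$ and the only chord of this path is $bc$. A \emph{bridge} is a path $v_ihv_j$ with $j\geq i+2$, where $h$ is neither $a$ nor a neighbour of $a$. It is \emph{full} if $h$ is adjacent to all of $v_i,\dots,v_j$. In that case $v_{i+1},\dots,v_{j-1}$ is a fan. The inner face on $bc$ gives a bridge, and if this bridge is full then (iii) holds.

So we may choose a bridge $v_ihv_j$ that is not full, with as few faces as possible inside the cycle $av_ihv_j$. By minimality $h$ is adjacent to none of $v_{i+1},\dots,v_{j-1}$. Put $u=v_{i+1}$. A separating triangle of $G/au$ would come from a bridge ending at $u$, so either (i) holds or there is such a bridge. Its middle vertex $h'$ lies strictly inside the cycle. Let $v_{i'}$ and $v_{j'}$ be the first and last neighbours of $h'$ on the path. Then $i\leq i'<j'\leq j$, and $v_{i'}h'v_{j'}$ is full by minimality. After its fan is removed, $ah'$ lies in only two triangles, and $h,h'$ are still interior vertices. Hence (ii) holds.
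\end{proof}

\subsection{Two interpolation problems}

The following problems will arise when we magnify a neighbourhood of a short edge. Put $\lambda=X+Y$ and $L=Z-\lambda$, and let $L$ meet $X,Y,Z$ at $P_X,P_Y,P$. Let $A_X=I_{P_X}^m+N(ZY^2)$, with levels taken along $X$ in the coordinates $(X,Y,Z)$. Define $A_Y$ by exchanging $X$ and $Y$. Thus if $\phi\in A_X$, $i<m$ and $f(\zeta)$ is the coefficient of $X^i$ in $\phi(X,1,\zeta)$, then
\begin{equation}\label{eq:AX}
f\equiv g \pmod{(\zeta-1)^{m-i}}\quad\text{for some } g\in\operatorname{span}\{\zeta^k: m-i\leq k<i\}.
\end{equation}

\begin{lemma}\label{lem:marked}
We have $A_X\cap A_Y\cap Q^+(Z,P)=N(P_X,P_Y,P)$.
\end{lemma}

\begin{proof}
The left side contains the right. If it is larger then, by Lemma \ref{lem:basic}(a) and (c), it contains a non-zero form $X^iY^jZ^k\chi$ with $i,j\geq T$ and $k\geq t$, where none of $X,Y,Z$ divides $\chi$. By symmetry assume $i\leq j$, so that $i<m$.

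Suppose $k\geq i$. In (\ref{eq:AX}) the non-zero polynomial $f=\zeta^k\chi(0,1,\zeta)$ has no term in common with $g$. So $f-g$ is non-zero and has at most $(2m-i-j-k)+(2i-m)\leq m-i$ terms. This contradicts Lemma \ref{lem:classical}(a).

Hence $k<i\leq j$ and $\deg\chi\leq 2m-3-3k$. Since $k\geq t$ we have $2m-2-3k\leq m-k$. Membership of $Q^+(Z,P)$ now forces $\lambda^{2m-2-3k}$ to divide the non-zero form $\chi(X,Y,0)$, a contradiction.
\end{proof}

Let $\F^{<t}$ be the space of forms in $\F$ of degree less than $t$ in $Z$. Equivalently, it is the sum of the levels $0,\dots,t-1$ along $L$ in the coordinates $(L,X,Y)$.

\begin{lemma}\label{lem:unmarked}
If $P'\in L\setminus\{P\}$ is sufficiently close to $P$, then
\[
A_X\cap A_Y\cap(I_P^m+(Z^t))\cap(I_{P'}^m+\F^{<t})=N(P_X,P_Y,P,P').
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:zero}
A_X\cap A_Y\cap\F^{<t}\cap(Q(L,P)+(Z^t))=0.
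\end{equation}
Suppose $X^iY^j\chi$ is a non-zero member, where neither $X$ nor $Y$ divides $\chi$, and assume $i\leq j$. Put $\ell=m-i$ and $\nu=\deg\chi$, so that $\nu\leq2\ell-1$. The polynomial $f=\chi(0,1,\zeta)$ is non-zero and has degree less than $t$. Take $g$ as in (\ref{eq:AX}). If $\ell\geq t$ then $g=0$ and hence $f=0$. So $\ell<t\leq i$, and $\nu<m$.

The ideal $Q(L,P)+(Z^t)$ is generated by forms in $\lambda$ and $Z$, and $X,Y$ are non-zero-divisors modulo it. It therefore contains $\chi$. A generator $L^\kappa\lambda^{\kappa'}$ of $Q(L,P)$ of degree at most $\nu$ has $2\kappa\geq 2m-\nu>2i$. Setting $X=0$ and $Y=1$, we obtain a polynomial $F$ such that
\[
\deg F\leq\nu,\qquad (\zeta-1)^{i+1}\mid F,\qquad F\equiv f\pmod{\zeta^t}.
\]
Since $f\neq0$ and $\deg f<t$, we have $F\neq0$, and so $i<\nu$. Now $F-f+g$ has degree at most $\nu<2\ell$ and is divisible by both $\zeta^\ell$ and $(\zeta-1)^\ell$. Thus $F=f-g$. This has degree less than $i$, which is impossible. Hence (\ref{eq:zero}) holds.

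Put $U=I_P^m+N(P_X,P_Y,P')$. By Lemma \ref{lem:limit}(b), $U$ tends to $Q(L,P)$ as $P'\to P$. By Lemma \ref{lem:basic}(a) and (b), both $U$ and $Q(L,P)$ meet $I_P^m+(Z^t)$ in exactly $I_P^m$. So $U+(Z^t)$ tends to $Q(L,P)+(Z^t)$. It follows that (\ref{eq:zero}) holds with $U$ in place of $Q(L,P)$ when $P'$ is close to $P$.

Now let $\phi$ belong to the left side of the lemma. Write $\phi=\phi^-+\phi^+$ with $\phi^-\in\F^{<t}$ and $\phi^+\in(L^t)$. The spaces $I_{P_X}^m+(X^T)$, $I_{P_Y}^m+(Y^T)$ and $I_{P'}^m$ are direct sums of their levels along $L$. Together with Lemma \ref{lem:basic}(a) and (b), this gives $\phi^+\in N(P_X,P_Y,P')$. Hence $\phi^-\in A_X\cap A_Y\cap(U+(Z^t))$, and so $\phi^-=0$. Finally $\phi=\phi^+$ lies in $I_P^m$ by Lemma \ref{lem:basic}(b). The reverse inclusion is clear.
\end{proof}

\subsection{Admissible contractions}

Suppose $u$ is an interior neighbour of $a$ and $au$ lies in exactly two triangles, $aux$ and $auy$. We call the neighbours of $u$ other than $a,x,y$ its \emph{children}. They are the new neighbours of $a$ in $G/au$.

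\begin{proposition}\label{prop:split}
Let $G$ and $G'=G/au$ be rooted triangulations, with $u$ as above, such that one of the following holds:
\begin{enumerate}[(a)]
\item $u$ is unmarked and has a child, and $G$ and $G'$ have the same marking;
\item $u$ is marked in $G$ and one of its children is marked in $G'$;
\item $u$ is marked in $G$ and has no child, and $G'$ has no marked vertex.
\end{enumerate}
If $G'$ is good then $G$ is good.
\end{proposition}

\begin{proof}
Fix a good placement of $G'$. Let $w$ be any child in case (a) and the marked child in case (b), and put $P=P_{aw}$. In case (c) put $P=P^*$. Thus $P=P^*$ exactly when $u$ is marked. Choose coordinates so that $L_x=X$, $L_y=Y$, $L_a=Z$ and $\lambda=X+Y$ vanishes at $P$. Replace $L_w$ by $L_w+\delta X$, omitting this step in case (c), and put
\[
L_u=Z-\eps\lambda .
\]
If $\delta>0$ is small and $\eps>0$ is small in terms of $\delta$, then this is a placement of $G$.

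For $v\neq a,u$, define $N_v'$ in the same way as $N_v$ but without the points $P_{ux}$ and $P_{uy}$. As $\delta,\eps\to0$, it tends to the space $N_v$ of $G'$. Given a relaxed motion $\phi$ of $G$, let $\theta_v$ be the component of $\phi_v$ orthogonal to $N_v'$, and put $\|\theta\|=\max_{v\neq a,u}\|\theta_v\|$. Unless we say otherwise, implied constants may depend on $\delta$ but not on $\eps$ or $\phi$.

Choose three of the points defining $N'_x$, one of which is $P_{ax}$. They are the zeros of a cubic $q_x=Z(Y+\gamma Z)(Y+\gamma'Z)$, and $N_x'\subseteq N(q_x)$. We will use the following property.
\begin{quote}
$(*)$ If $X^iY^jZ^k\in\F$ and $m-i\leq k<i$, then $N(q_x)$ contains a form which equals this monomial modulo $Z^{k+1}$ and is bounded independently of $\delta$.
\end{quote}
For $i<m$ such a form is $X^iq_x^{m-i}Y^{i-1-k}Z^{k-m+i}$, and for $i\geq m$ it is the monomial itself.

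By (M3), each monomial of $\theta_x$ with $k<t$ has $i\geq m-k\geq T>k$. Removing these monomials by $(*)$, in order of increasing $k$, we obtain
\begin{equation}\label{eq:xi}
\phi_x\in N(q_x)+\xi_x,\qquad \xi_x\in(Z^t),\qquad \|\xi_x\|=O(\|\theta\|),
\end{equation}
uniformly in $\delta$. The same applies to $y$.

Let $\sigma$ be the substitution $Z\mapsto\eps Z$. Then $\sigma L_u=\eps L$ and $\eps^{-1}\sigma q_x\to ZY^2$ as $\eps\to0$. By Lemma \ref{lem:limit}(a), the space $A_X(\eps)=\sigma(I_{ux}^m+N(q_x))$ tends to $A_X$. The analogous space $A_Y(\eps)$ tends to $A_Y$. Division by $L^k$ leaves a remainder of degree less than $k$ in $Z$, so
\begin{equation}\label{eq:unzoom}
\|\sigma\eta\|=O(\eps^k\|\theta\|)\quad\text{implies}\quad \dist(\eta,(L_u^k))=O(\eps\|\theta\|).
\end{equation}

\begin{claim}\label{claim:marked}
Suppose $u$ is marked and put $s=\max\{t,\lceil(2m-2)/3\rceil\}$. Then there is $\psi\in Q^+(Z,P)\cap(Z^t)$, with $\|\psi\|=O(\|\theta\|)$ uniformly in $\delta$, such that
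\[
\dist\big(\phi_u-\psi,\ N(P_{ux},P_{uy},P)+(L_u^s)\big)=O(\eps\|\theta\|).
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:marked}]
Start with $\psi=0$ and consider $k=t,\dots,s-1$ in turn. Suppose $\phi_x-\psi\in N(q_x)+\xi_x$ and $\phi_y-\psi\in N(q_y)+\xi_y$ with $\xi_x,\xi_y\in(Z^k)$. By Hermite interpolation there is a unique form $H(X,Y)$ of degree $2m-1-k$ which is divisible by $\lambda^{2m-2-3k}$, agrees modulo $X^{k+1}$ with the coefficient of $Z^k$ in $\xi_x$, and agrees modulo $Y^{k+1}$ with that in $\xi_y$. Indeed these are $2m-k$ conditions at three fixed points.

Add $Z^kH\in Q^+(Z,P)$ to $\psi$ and subtract it from $\xi_x$ and $\xi_y$. The remaining monomials $X^iY^jZ^k$ of $\xi_x$ have $i>k\geq m-k$, so $(*)$ removes them. The same is true for $y$, and we may continue with $k+1$. At the end $\xi_x,\xi_y\in(Z^s)$, and $\psi,\xi_x,\xi_y$ have norm $O(\|\theta\|)$ uniformly in $\delta$.

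By (M1), $\sigma(\phi_u-\psi)$ is within $O(\eps^s\|\theta\|)$ of both $A_X(\eps)$ and $A_Y(\eps)$. By (M4) it lies in the $\sigma$-invariant space $Q^+(Z,P)$. Lemmas \ref{lem:stable} and \ref{lem:marked} show that it is within $O(\eps^s\|\theta\|)$ of $N(P_X,P_Y,P)=\sigma N(P_{ux},P_{uy},P)$. Now apply (\ref{eq:unzoom}).
\end{proof}

\begin{claim}\label{claim:small}
In all three cases, $\dist(\phi_u,(L_u^t))=O(\eps\|\theta\|)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:small}]
If $u$ is marked, this follows from Claim \ref{claim:marked} and Lemma \ref{lem:basic}(a), because $\psi$ is within $O(\eps\|\theta\|)$ of $(L_u^t)$. So consider case (a). We have $\phi_u-\theta_w\in I_{uw}^m$, and $\sigma\theta_w$ is within $O(\eps^t\|\theta\|)$ of $\F^{<t}$. Together with (\ref{eq:xi}) and (M3), this shows that $\sigma\phi_u$ is within $O(\eps^t\|\theta\|)$ of each of
\[
A_X(\eps),\qquad A_Y(\eps),\qquad I_P^m+(Z^t),\qquad \sigma I_{uw}^m+\F^{<t}.
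\]
As $\eps\to0$ these tend to the four spaces in Lemma \ref{lem:unmarked}, where $P'$ is the point of $L$ at which the perturbed form $L_w(X,Y,0)$ vanishes. This point is distinct from $P$, and is close to $P$ since $\delta$ is small. All four spaces contain $\sigma N(P_{ux},P_{uy},P,P_{uw})$, which tends to $N(P_X,P_Y,P,P')$ and lies in $(L^t)$. The claim follows from Lemma \ref{lem:stable} and (\ref{eq:unzoom}).
\end{proof}

Now let $\delta\to0$, with $\eps=\eps(\delta)$ tending to zero sufficiently fast. Suppose that along some such sequence there are relaxed motions with $\|\theta\|=1$. We may assume $\theta$ converges to some $\theta^0$. We check that $\theta^0$ is a relaxed motion of $G'$.

Each condition shared by $G$ and $G'$ holds for $\theta$, and hence for $\theta^0$. If $v$ is a child, then $\theta_v-\phi_u\in I_{uv}^m$, and $I_{uv}^m+(L_u^t)$ tends to $I_{av}^m+(Z^t)$. So Claim \ref{claim:small} gives (M3) at $v$. In case (b), Claim \ref{claim:marked} shows that the bounded form $\theta_w-\psi$ is within $O(\eps)$ of
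\[
I_{uw}^m+N(P_{ux},P_{uy},P)+(L_u^s).
\]
Apply Lemma \ref{lem:limit}(a) as $\eps\to0$ and then Lemma \ref{lem:limit}(b) as $\delta\to 0$, working level by level. This space tends to $Q(Z,P)+(Z^s)$, which is contained in $Q^+(Z,P)$. Since $\psi\in Q^+(Z,P)$, we obtain (M4) at $w$.

Thus $\theta^0$ is a non-zero relaxed motion of $G'$ orthogonal to all the trivial ones, a contradiction. Hence $G$ has a placement of the above form in which every relaxed motion has $\theta=0$. Claim \ref{claim:small} then gives $\phi_u\in(L_u^t)$, while $\phi_x\in N_x'\subseteq(X^t)$ and $\phi_y\in N_y'\subseteq(Y^t)$. By (M1), (M3) and Lemma \ref{lem:basic}(b), $\phi_u$ lies in $I_{ux}^m$, $I_{uy}^m$ and $I_{au}^m$. It lies in $I_{uv}^m$ for each child $v$ because $\phi_v\in N'_v$. Finally (M1) gives $\phi_x\in I_{ux}^m$ and $\phi_y\in I_{uy}^m$, so $\phi$ is trivial.
\end{proof}

\section{Main result}

Proposition \ref{prop:split} does not cover unmarked vertices of degree three. We deal with these first and then prove Theorem \ref{thm:main}.

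\subsection{Vertices of degree three}\label{subsec:three}

To \emph{insert} a vertex in an inner face is to add a new vertex joined to the three vertices of that face.

\begin{lemma}\label{lem:leaf}
Let $axy$ be an inner face of a good rooted triangulation $G'$, in which $x$ has $n_x$ points and $y$ has $n_y$ points. Suppose that $n_x,n_y\geq4$, or that $n_x\geq3$ and $n_y\geq6$. Then inserting an unmarked vertex $u$ in $axy$ gives a good rooted triangulation.
\end{lemma}

\begin{proof}
Take a good placement of $G'$, with $L_x=X$, $L_y=Y$ and $L_a=Z$, and add a general line $L_u$. Let $\phi$ be a relaxed motion. Its restriction to $G'$ is trivial. By Lemma \ref{lem:basic}(a) and (c), after subtracting a member of $N_u$ we may assume $\phi_u\in(X^TY^TZ^t)$. If $\phi_u=0$ then $\phi$ is trivial. Otherwise
\begin{equation}\label{eq:leaf}
\phi_u=X^{m-\alpha}Y^{m-\beta}Z^t\chi,\qquad \alpha,\beta<t<\alpha+\beta,
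\end{equation}
where $\chi$ has degree $\alpha+\beta-t-1$ and is divisible by neither $X$ nor $Y$.

Consider level $m-\alpha$ along $X$. This level of $\phi_u$ is a non-zero member $f$ of the space $W$ of multiples of $Y^{m-\beta}Z^t$, which has dimension $\alpha+\beta-t<\alpha$. This level of $\phi_x$ is a member $F$ of the corresponding level $V$ of the space $N_x$ of $G'$. By (\ref{eq:level}), $\dim V=\max\{0,m-(n_x-1)\alpha\}$.

Some point of $x$ in $G'$ lies on neither $Y$ nor $Z$. So a member of $V\cap W$ has at least $(m-\beta)+t+\alpha$ zeros, counted with multiplicity. Its degree is $m+\alpha-1$, and hence $V\cap W=0$.

By (M1), the non-zero form $F-f\in V\oplus W$ vanishes to order at least $\alpha$ at $P_{ux}$. There are finitely many possibilities for $V\oplus W$, and none depends on $L_u$. As $L_u$ is general, Lemma \ref{lem:classical}(b) gives $\dim V+\dim W>\alpha$. Thus $\dim V>0$ and $(n_x-1)\alpha<m-t+\beta$. Using $m\leq 2t$ and symmetry, we obtain
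\begin{equation}\label{eq:ineq}
(n_x-1)\alpha-\beta<t\qquad\text{and}\qquad (n_y-1)\beta-\alpha<t.
\end{equation}
If $n_x,n_y\geq4$, add these inequalities. If $n_x\geq3$ and $n_y\geq6$, add twice the first to the second. In both cases $\alpha+\beta<t$, contradicting (\ref{eq:leaf}).
\end{proof}

The triangle $abc$ is good by (M2), and $b$ and $c$ each have four points. So Lemma \ref{lem:leaf} shows that $K_4$, with no marked vertex, is good. Its interior vertex has only three points, but we can still insert two vertices beside it at the same time.

\begin{lemma}\label{lem:pair}
Let $h$ be the interior vertex of $K_4$. The unmarked rooted triangulation obtained by inserting $u$ in $ahb$ and $u'$ in $ahc$ is good.
\end{lemma}

\begin{proof}
Take a good placement of $K_4$, then a general line $L_u$, and then a general line $L_{u'}$. Let $\phi$ be a relaxed motion. Apply the previous proof to $u$ with $(x,y)=(h,b)$ and to $u'$ with $(x,y)=(h,c)$. We may assume that each of $\phi_u,\phi_{u'}$ is either zero or of the form (\ref{eq:leaf}), with parameters $\alpha,\beta$ and $\alpha',\beta'$ respectively. If both are zero then $\phi$ is trivial. Otherwise, by symmetry, we may suppose that $\phi_u\neq0$ and that either $\phi_{u'}=0$ or $\alpha'\leq\alpha$. By (\ref{eq:leaf}) and (\ref{eq:ineq}) we have $3\beta-\alpha<t<\alpha+\beta$, so $\beta<\alpha$. Likewise $\beta'<\alpha'$ if $\phi_{u'}\neq0$.

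Consider level $m-\alpha$ along $L_h$, with $f\in W$ and $F\in V$ as before. Here $\dim V=m-2\alpha$. Let $f'$ be this level of $\phi_{u'}$. If $\phi_{u'}\neq0$ and $\alpha'=\alpha$, let $W'$ be the analogue of $W$ for $u'$, and otherwise put $W'=0$. Then $f'\in W'$ and $V\cap W'=0$. Moreover $W$ and $W'$ both have dimension less than $2\alpha-t$.

Let $V_0$ consist of the members of $V$ that agree with some member of $W$ to order $\alpha$ at $P_{hu}$. Since $\dim W<\alpha$, Lemma \ref{lem:classical}(b) shows that $F$ is a non-zero member of $V_0$ and that $\dim V_0=\dim V+\dim W-\alpha$. Therefore
\[
\dim(V_0\oplus W')<(m-3\alpha)+2(2\alpha-t)\leq\alpha .
\]
The finitely many possibilities for $V_0\oplus W'$ do not depend on $L_{u'}$. But the non-zero form $F-f'$ lies in this space and vanishes to order at least $\alpha$ at the general point $P_{hu'}$. This contradicts Lemma \ref{lem:classical}(b).
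\end{proof}

\subsection{Proof of the main result}\label{subsec:proof}

\begin{proposition}\label{prop:good}
Let $G$ be a plane triangulation with outer face $abc$ and no separating triangle. Then, for every frame, $G$ can be made good by marking at most one interior neighbour of $a$.
\end{proposition}

\begin{proof}
We use induction on the number of vertices. We have already dealt with the triangle and $K_4$, so Lemma \ref{lem:reducible} applies and every interior neighbour of $a$ has a child. It suffices to find such a neighbour $u$ for which $G/au$ has a good marking. Indeed, if the marked vertex is a child of $u$ then we mark $u$ and apply Proposition \ref{prop:split}(b). Otherwise we keep the marking and apply Proposition \ref{prop:split}(a).

If Lemma \ref{lem:reducible}(i) holds, or if (ii) holds with $f=1$, then we are done by induction. So let $z_1,\dots,z_f$ be the fan, with $f\geq2$ and common neighbour $h$. Let $x$ and $y$ be the neighbours of $a$ just before $z_1$ and just after $z_f$, and let $G'$ be obtained by removing the fan. Take $u=z_2$. Then $G/au$ is obtained from $G'$ by inserting $z_1$ in $axh$, then $z_f$ in $ahy$ if $f\geq3$, and then $z_i$ in $ahz_{i+1}$ for $i=f-1,\dots,3$.

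\medskip
\noindent\textbf{Case 1. Lemma \ref{lem:reducible}(ii) holds.}

By induction $G'$ has a good marking. It has minimum degree at least four, so $x,y,h$ each have at least four points. Hence Lemma \ref{lem:leaf} applies to the insertions of $z_1$ and $z_f$. At each later insertion $h$ has at least six points and $z_{i+1}$ has three, so Lemma \ref{lem:leaf} applies again.

\medskip
\noindent\textbf{Case 2. Lemma \ref{lem:reducible}(iii) holds.}

Here $G'=K_4$, which we leave unmarked. If $f=2$, insert $z_1$ as a marked vertex using Proposition \ref{prop:split}(c). If $f\geq3$, insert $z_1$ and $z_f$ using Lemma \ref{lem:pair}. If $f\geq4$, next insert $z_{f-1}$ as a marked vertex using Proposition \ref{prop:split}(c). Now $h$ has six points, and Lemma \ref{lem:leaf} applies to the remaining insertions.

\medskip
In both cases $G/au$ has a good marking, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
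By Lemma \ref{lem:dual} it suffices to find a placement of $\Delta$ with only trivial motions. Enclose $\Delta$ in a large triangle and triangulate the region between them. Every motion of $\Delta$ extends by zero to a motion of the resulting plane triangulation. So it is enough to prove that every plane triangulation $G$ has a placement with only trivial motions. We use induction on the number of interior vertices. If there are none then the assertion is clear.

Choose a triangle $abc$ of $G$, possibly the outer one, which has at least one vertex inside it and, subject to this, as few as possible. Let $H$ consist of this triangle and everything inside it, and let $G_0$ be obtained from $G$ by deleting the vertices inside it. Then $H$ has no separating triangle. By induction we may fix a placement of $G_0$ with only trivial motions.

The only plane triangulation with adjacent vertices of degree three is $K_4$, which has just one interior vertex. We may therefore label the triangle so that neither $b$ nor $c$ is an interior vertex of degree three in $G_0$.

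We next choose a frame on the lines $L_a,L_b,L_c$. If $b$ is interior in $G_0$, let $M_b$ consist of $P_{ab}$, $P_{bc}$ and the points $P_{bv}$ for two further neighbours $v$ of $b$ in $G_0$. Choose $M_c$ in the same way. If $a$ is interior, let $P^*=P_{av}$ for a neighbour $v\neq b,c$ of $a$ in $G_0$. For outer vertices make these choices arbitrarily.

By Proposition \ref{prop:good}, $H$ has a marking and a good placement for this frame. Perturb the lines of its interior vertices so that they avoid $P^*$ and, together with the lines of $G_0$, form a placement of $G$. Let $\phi$ be a motion of this placement. Its restriction to $G_0$ is trivial, and $\phi$ is zero at outer vertices. Hence (M2) holds and
\[
\phi_a\in N(P_{ab},P_{ac},P^*)\subseteq(L_a^t).
\]
So the restriction of $\phi$ to $H-a$ satisfies (M1), (M2) and (M3). If $H$ has a marked vertex $w$, then in addition
\[
\phi_w\in I_{aw}^m+N(P_{ab},P_{ac},P^*).
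\]

As the perturbation tends to zero, Lemma \ref{lem:limit}(b) shows that this last space tends to $Q(L_a,P^*)\subseteq Q^+(L_a,P^*)$. The other conditions, and the spaces $N_v$ of $H$, vary continuously. Every solution of the limiting conditions is a relaxed motion of a good placement, and so is trivial. By Lemma \ref{lem:stable}, if the perturbation is small enough then every motion has $\phi_v\in N_v$ for all vertices $v\neq a$ of $H$. It follows that $\phi_a\in I_{av}^m$ for every edge $av$ of $H$ as well. Thus every motion of $G$ is trivial.
\end{proof}

\section{Concluding remarks}

The threshold in Theorem \ref{thm:main} cannot be replaced by $2r-1$. If $\Delta$ is a planar drawing of the octahedron with generic vertices, then $\LB(\Delta,2,3)=7$, whereas the cubic polynomials already form a space of dimension 10. We have not decided the case $d=2r$. Equality holds there for $r=1$ by Billera's theorem, and it would be interesting to know whether it holds for all generic triangulations and all $r$. The degree counts in Lemmas \ref{lem:marked} and \ref{lem:unmarked} use $d=2r+1$, and our argument does not cover $C^2$ quartics.

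For a given triangulation, the proof of Lemma \ref{lem:dual} shows that the formula holds for all vertex positions outside a proper algebraic subset. Our proof does not describe that subset. In particular it says nothing about the well known question of whether every triangulation attains Schumaker's bound for $C^1$ cubics.

\end{document}
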